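# Full replica symmetry breaking in the XY and Heisenberg spin glasses

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the structure of the Parisi measure of the mean-field spin glass with spins on the sphere $S^{n-1}$, for every $n\ge2$. This includes the XY and Heisenberg models. At every temperature, with or without an isotropic Gaussian field, the support is an interval. In zero field and below the critical temperature, the measure consists of a smooth, strictly positive density on $[0,q_+]$ and one atom at $q_+$. At zero temperature, the Parisi functional has a smooth, strictly increasing minimizer.

## 1. Introduction

Soon after the work of Sherrington and Kirkpatrick [SK], their model was extended to classical $n$-component spins [AJKT]. The cases $n=2$ and $n=3$ are the XY and Heisenberg spin glasses. Replica calculations predict a continuous breaking of replica symmetry throughout the low-temperature phase; see [GT, KMGP], and [SY] for the instability in a random field. Panchenko [P] proved a variational formula for the free energy. We prove the predicted structure of its order parameter.

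Fix $n\ge2$ and let $\lambda$ be the uniform probability measure on $S^{n-1}$. Let $g_{ij}\in\mathbb R$ and $z_i\in\mathbb R^n$ be independent standard Gaussians. For $\sigma\in(S^{n-1})^N$, $\beta>0$ and $h\ge0$, define
$$
H_N(\sigma)=\frac1{\sqrt{2N}}\sum_{i,j=1}^Ng_{ij}\,\sigma_i\cdot\sigma_j,\qquad
F_N=\frac1N\mathbb E\log\int e^{\beta H_N(\sigma)+h\sum_iz_i\cdot\sigma_i}\,d\lambda^{\otimes N}.
$$

Put $L=\beta^2/n$ and $t_0=-h^2$. For a probability measure $\mu$ on $[0,1]$, set $m(t)=\mu([0,t/L])$ on $[0,L]$ and $m=0$ on $[t_0,0)$. The Parisi PDE on $[t_0,L]\times\mathbb R^n$ is
$$
\partial_tu+\tfrac12\big(\Delta u+m(t)|\nabla u|^2\big)=0,\qquad u(L,x)=f(x):=\log\int e^{x\cdot\sigma}d\lambda(\sigma),\tag{1.1}
$$
and the Parisi functional is
$$
\mathcal P(\mu)=u(t_0,0)-\frac1{2L}\int_0^Lt\,m(t)\,dt .
$$

The formula in [P] involves matrix-valued paths and a supremum over the self-overlap. For the present model it reduces to $\mathcal P$.

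**Proposition 1.1 (Scalar formula).** *We have $\lim_NF_N=\min_\mu\mathcal P(\mu)$, and the minimizer $\mu_{\beta,h}$ is unique.*

**Theorem 1.2 (Positive-temperature structure).** *For all $n\ge2$, $\beta>0$ and $h\ge0$, the support of $\mu_{\beta,h}$ is an interval $[q_-,q_+]\subset[0,1)$. If $q_-<q_+$, then*
$$
\mu_{\beta,h}(dq)=c_-\delta_{q_-}(dq)+\varrho(q)\mathbf 1_{[q_-,q_+]}(q)\,dq+c_+\delta_{q_+}(dq).
$$
*Here $\varrho$ is smooth and strictly positive on $[q_-,q_+]$, $c_+>0$, and $c_->0$ if and only if $h>0$.*

*If $h=0$, then $q_-=0$, and $q_+>0$ if and only if $\beta>n$. In that case $\int q\,d\mu_{\beta,0}=1-n/\beta$, so $q_+\to1$ as $\beta\to\infty$.*

For the ground state, let $\mathcal U$ be the set of nondecreasing, right-continuous, integrable functions $\gamma:[0,1)\to[0,\infty)$. Let $u_\gamma$ solve the equation in (1.1) on $[0,1]$ with coefficient $\gamma$ and terminal datum $|x|$. It is defined for bounded step functions and extended by $L^1$ continuity. Set
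$$
\mathcal P_\infty(\gamma)=u_\gamma(0,0)-\frac12\int_0^1s\gamma(s)\,ds .
$$

**Theorem 1.3 (Zero-temperature structure).** *For every $n\ge2$,*
$$
\lim_{N\to\infty}\frac1N\mathbb E\max_\sigma H_N(\sigma)=\frac1{\sqrt n}\min_{\gamma\in\mathcal U}\mathcal P_\infty(\gamma).
$$
*The minimum is attained at a function $\gamma_\star\in C^\infty([0,1))$ with $\gamma_\star(0)=0$ and $\gamma_\star'>0$ on $(0,1)$.*

**Remark 1.4.** The existence of a strictly increasing minimizer is the vector analogue of the no-overlap-gap assumption of [M, EMS]. We do not analyze algorithms here. We also do not treat a uniform field, which destroys rotation invariance.

The support problem has been solved for Ising spins. Auffinger and Chen [AC1] obtained the basic regularity results. Auffinger, Chen and Zeng [ACZ] showed that the support is infinite at zero temperature, and Zhou [Z] proved interval support near the critical temperature. Lopatto proved interval support at all temperatures, first in zero field [L1] and then in a uniform field [L2]. H.-B. Chen [C4] proved full support at zero temperature. For vector spins, the known results concern the variational formula, its convexity and its symmetries [P, C1, C2, C3, I]. We know of no earlier proof of interval support for any $n\ge2$.

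We follow [L1, C4] in excluding gaps through the third derivative of the self-consistency function $\Gamma$. As in those papers, we use shape properties of the PDE solution and of a transformed density. Propositions 3.2 and 3.3 are radial counterparts of one-dimensional properties used in [L2]. That paper also derives positivity of the density from the inequality that excludes gaps. Strict convexity of $\Gamma'$ on gaps appears, for Ising spins, in [Pei].

The covariance arguments of [L1, C4] require the integrand of $\Gamma''$ to change sign only once. For $n\ge2$ this can fail, because the angular terms make the integrand negative both near the origin and near infinity. We instead integrate by parts twice against an explicit cubic expression in the Hessian eigenvalues. This reduces the inequality $\Gamma'''>0$ to the positivity of one $3\times3$ matrix of polynomials.

**Organization of the paper.** Section 2 records the variational conditions. Section 3 proves the shape properties, and Section 4 proves the main inequality. Section 5 deduces Theorems 1.2 and 1.3. Appendix A proves the formula in Proposition 1.1, and Appendix B proves two technical lemmas.

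## 2. Variational structure

### 2.1. The PDE and the diffusion

In this subsection and in Sections 3 and 4, $t_0<L$ are arbitrary, and $m:[t_0,L]\to[0,1]$ is any nondecreasing right-continuous function. Let $X$ solve
$$
dX_t=m(t)\nabla u(t,X_t)\,dt+dW_t,\qquad X_{t_0}=0 .
$$

We use the following standard facts. See [AC1, AC2] for $n=1$ and [C2] for vector spins.

- The function $u$ is radial, nonnegative, convex and one-Lipschitz in $x$.
- Its spatial derivatives of positive order are bounded and jointly continuous.
- If $m_l\to m$ in $L^1$, then $u$ and all its spatial derivatives converge uniformly, and the diffusions converge pathwise.
- On an interval where $m$ is a positive constant, $e^{mu}$ solves the backward heat equation.

Subscripts denote spatial derivatives at $(t,X_t)$, and repeated indices are summed. Itô's formula gives
$$
\begin{aligned}
du_i&=u_{il}\,dW_l,\qquad du_{ij}=-m\,u_{il}u_{lj}\,dt+u_{ijl}\,dW_l,\\
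du_{ijp}&=-m\,(u_{il}u_{ljp}+u_{jl}u_{lip}+u_{pl}u_{lij})\,dt+u_{ijpl}\,dW_l .
\end{aligned}\tag{2.1}
$$
The second identity, for the diffusion started at $(t,x)$, shows that $\nabla^2u(t,x)\succeq\mathbb E\nabla^2f(X_L)\succ0$.

Using Euclidean norms on tensors, define
$$
\Gamma=\mathbb E|\nabla u|^2,\quad S=\mathbb E|\nabla^2u|^2,\quad D=\mathbb E|\nabla^3u|^2,\quad T=\mathbb E\operatorname{tr}(\nabla^2u)^3,
$$
$$
J=\mathbb E\big[\,|\nabla^4u|^2-12m\,u_{ij}u_{ipl}u_{jpl}+6m^2\operatorname{tr}(\nabla^2u)^4\big].
$$
By (2.1), these functions of $t$ satisfy, in integral form,
$$
\Gamma'=S,\qquad S'=D-2mT,\qquad D'-2mT'=J .\tag{2.2}
$$
More generally, the expectation $M(t)$ of any polynomial in the derivatives of positive order satisfies
$$
M'=M_0+mM_1,\tag{2.3}
$$
where $M_0$ and $M_1$ are expectations of the same kind.

We have $T>0$. For $t>t_0$ we also have $D(t)>0$. Indeed, $X_t$ has a positive density, and a strictly convex Lipschitz function is not quadratic.

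### 2.2. Optimality

**Lemma 2.1 (Variational conditions).** *The functional $\mathcal P$ has a unique minimizer $\mu$. If $t/L\in\operatorname{supp}\mu$, then $t<L$ and*
$$
\Gamma(t)=t/L,\qquad S(t)\le1/L .\tag{2.4}
$$
*If $h>0$, then $0\notin\operatorname{supp}\mu$.*

*Proof.* The arguments are those of [AC2, JT]. A minimizer exists by weak compactness. Subtract two copies of (1.1) and represent the resulting linear equation by a diffusion. This shows that the derivative of $\mathcal P$ in the direction $\tilde m-m$ is
$$
\frac12\int_0^L\big(\Gamma(t)-t/L\big)\big(\tilde m(t)-m(t)\big)\,dt .
$$
Hence, at every support point, $t$ minimizes the $C^2$ function $\mathcal V(t)=\int_t^L(\Gamma(s)-s/L)\,ds$ on $[0,L]$. Now $\mathcal V'(L)=1-\Gamma(L)>0$. Also $\mathcal V'(0)=-\Gamma(0)$, which is negative if $h>0$ and zero if $h=0$. The first- and second-order conditions give the assertions about the support.

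For uniqueness, let $v$ be adapted with $|v|\le1$, and let $dX^v=mv\,dt+dW$ with $X^v_{t_0}=0$. Itô's formula gives
$$
u(t_0,0)=\mathbb E\Big[f(X^v_L)-\tfrac12\int m|v|^2dt\Big]+\tfrac12\,\mathbb E\int m\,|v-\nabla u(t,X^v_t)|^2dt .\tag{2.5}
$$
The first term on the right is convex in $m$. So, given two minimizers, the optimal control for their midpoint is optimal for both. Both coefficients equal one near $L$. The two martingales $\nabla u(t,X_t)$ therefore agree near $L$, and hence at all times. By (2.1), the Hessians along the two diffusions agree. Comparing their drifts shows that the coefficients agree. ∎

## 3. Radial inequalities

### 3.1. The ratio $K$

Put $k=n-1$ and $r=|x|$. In Sections 3 and 4, a prime on a radial function denotes $\partial_r$, and a dot denotes $r\partial_r$. The Hessian of $u$ has the radial eigenvalue $C=u''$ and the tangential eigenvalue $A=u'/r$, the latter with multiplicity $k$. They satisfy
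$$
rA'=C-A,\qquad rA''=C'-2A' .\tag{3.1}
$$
Define the smooth even function
$$
K=-\frac{(\Delta u)'}{rC}=-\frac{C'+kA'}{rC}.
$$

**Lemma 3.1.** *Suppose that $K>0$ and $K'\le0$ at some time. Then $A'/r<0$ on $[0,\infty)$. For $r>0$, put*
$$
\theta=C/A\in(0,1),\qquad\eta=1-\theta,\qquad\tau=C'/A',\qquad\nu=rC''/A' .
$$
*Then*
$$
\dot\theta=-\eta(\tau-\theta),\qquad\dot\tau=\nu+2\tau-\tau^2,\tag{3.2}
$$
$$
\mathcal N:=\theta\nu+\eta\tau^2+(k-\theta)\tau-3k\theta\le0,\qquad\tau<\tfrac92\theta .\tag{3.3}
$$

*Proof.* By (3.1), $(r^{k+2}A')'=-r^{k+2}CK$. This gives $A'/r<0$, including at $r=0$, and hence $C<A$ for $r>0$. The identities (3.2) follow from (3.1).

Next, $K=(\tau+k)\eta/(\theta r^2)$, so $\tau+k>0$ and
$$
\frac{\dot K}K=\frac{\dot\tau}{\tau+k}+\frac\tau\theta-3 .
$$
Thus $\dot\tau\le(\tau+k)(3-\tau/\theta)$. By (3.2), this is the inequality $\mathcal N\le0$.

Finally, $\zeta=\tau/\theta$ tends to $3$ as $r\downarrow0$ and satisfies
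$$
\dot\zeta\le(\zeta+k/\theta)(3-\zeta)+\eta\,\zeta(\zeta-1).
$$
At $\zeta=9/2$ the right side equals $9-\frac{63}4\theta-\frac{3k}{2\theta}$. This is negative by the arithmetic–geometric mean inequality. So $\zeta$ never reaches $9/2$. ∎

**Proposition 3.2 (Monotonicity of $K$).** *If $m$ is a positive step function, then $K>0$ and $K'/r<0$ on $[t_0,L]\times[0,\infty)$.*

*Proof.* *Step 1: The equation for $K$.* Work in the backward time $s=L-t$, on an interval where $m$ is constant. Define
$$
\mathcal M\phi=\partial_s\phi-\tfrac12\big(\phi''+\tfrac kr\phi'-\tfrac k{r^2}\phi\big)-m(u'\phi)' .
$$
The PDE gives
$$
\mathcal M(\partial_su')=0,\qquad\mathcal M(rC)=rC(K-mA),\qquad\mathcal M(u'C)=-(CC'+kAA').
$$
The last identity uses $\frac12\Delta|\nabla u|^2=C^2+kA^2+u'(\Delta u)'$. Since $rCK=2mu'C-2\partial_su'$, we obtain
$$
\mathcal M(rCK)=-2m(CC'+kAA')=2mr\,(C^2K+kA'^2).
$$
The quotient rule now yields
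$$
\partial_sK=\tfrac12K''+\Big(\frac{k+2}{2r}+\frac{C'}C+mu'\Big)K'-K^2+m\Big[(A+2C)K+\frac{2kA'^2}C\Big].\tag{3.4}
$$

*Step 2: The terminal time and large $r$.* Since $\Delta f+|\nabla f|^2=1$, at $s=0$ we have $K=2A$. The product formula for Bessel functions gives $A=\sum_l2/(r^2+j_l^2)$, where the $j_l$ are the positive zeros of the Bessel function of order $n/2-1$. So the claim holds at $s=0$. By Lemma B.1, there is $R<\infty$ such that it holds for $r\ge R$ at all times.

*Step 3: A first zero is impossible.* Otherwise, there are a first time $s>0$ and a radius $r_*<R$ at which $K'/r=0$. At that time $K'\le0$ everywhere, so $K>0$ and Lemma 3.1 applies. Moreover, the left derivative in $s$ of $K'/r$ at $r_*$ is nonnegative.

Differentiate the bracket in (3.4) in $r$ and omit the term containing $K'$. By (3.1), the result is
$$
\Sigma:=(A'+2C')K+2k\Big(\frac{A'^2}C\Big)'=-\frac{A'^2}{rC}\Big(2\tau^2+\tau+9k-\frac{2k\tau}\theta\Big).
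$$
The last factor is positive. For $\tau\ge0$ this follows from $\tau<\frac92\theta$. For $\tau<0$ it follows from $\tau-2k\tau/\theta>0$. At the origin the factor tends to $21+3k$. Thus $\Sigma/r<0$ on $[0,\infty)$.

If $r_*>0$, then $K'=K''=0$ and $K'''\le0$ at $r_*$. Equation (3.4) gives $\partial_sK'\le m\Sigma<0$ there.

If $r_*=0$, then $K=K(0)+\kappa r^4+O(r^6)$ with $\kappa\le0$. Comparing coefficients of $r^2$ in (3.4) gives
$$
\partial_s(K'/r)\big|_{r=0}=(4k+20)\kappa+m\lim_{r\downarrow0}\Sigma/r<0 .
$$
Both cases are contradictory. ∎

### 3.2. The transformed density

Let $\rho$ be the density of $X_t$. As in [L1, C4], define $Q=\rho\,e^{-m(t)u}$. Put $\omega=-Q'/(rQ)$.

**Proposition 3.3 (Monotonicity of $\omega$).** *If $m$ is a positive step function and $t>t_0$, then $\omega$ is positive and nonincreasing in $r$. Moreover, $\rho$ has Gaussian decay.*

*Proof.* The function $Q$ starts from a multiple of $\delta_0$. By the Fokker–Planck equation, it solves the heat equation between the jumps of $m$. At a jump of size $\delta$ it is multiplied by $e^{-\delta u}\le1$. In particular it is bounded by a Gaussian, which gives the decay of $\rho$.

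On the first interval, $\omega$ is a positive constant in $r$. A jump replaces $\omega$ by $\omega+\delta A$, and $A$ is positive and decreasing by Proposition 3.2 and Lemma 3.1.

It remains to treat $\tilde Q=g_s*Q$, where $g_s$ is the heat kernel. We use total positivity, as in the proof of [C4, Proposition 3.7]. At $x=re_1$, differentiate first $Q$ and then $g_s$ under the convolution. This gives
$$
\tilde\omega\,r\tilde Q=\int g_s(x-y)\,y_1\,\omega Q\,dy,\qquad(1-s\tilde\omega)\,r\tilde Q=\int g_s(x-y)\,y_1\,Q\,dy .
$$
Write $\Psi=e^f$ and pass to polar coordinates. Then $\tilde\omega/(1-s\tilde\omega)$ is the average of $\omega(y)$ against the positive weight
$$
Q(y)\,e^{-y^2/2s}\,y^n\,\Psi'(ry/s)\,dy\qquad\text{on }(0,\infty).
$$
The Taylor coefficients of $\Psi'$ are nonnegative, so $z\mapsto\log\Psi'(e^z)$ is convex. Hence, for $r_1<r_2$, the ratio $\Psi'(r_2y/s)/\Psi'(r_1y/s)$ is nondecreasing in $y$. The average is therefore positive and nonincreasing in $r$. Since $1-s\tilde\omega>0$, the same holds for $\tilde\omega$. ∎

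## 4. The convexity inequality

**Theorem 4.1.** *There is $c=c(n)>0$ such that, for every nondecreasing right-continuous $m:[t_0,L]\to[0,1]$ and every $t\in(t_0,L)$,*
$$
J(t)\ge c\,m(t)^2\,\mathbb E\operatorname{tr}(\nabla^2u)^4 .\tag{4.1}
$$
*In particular, $S=\Gamma'$ is strictly convex on every interval where $m$ is a positive constant.*

*Proof.* The last assertion follows from (2.2) and (4.1). By Section 2.1, it suffices to prove (4.1) for positive step functions. Fix $t$, write $m=m(t)$, and use the variables of Lemma 3.1.

*Step 1: Reduction to a radial integral.* At $x=re_1$, let Greek indices denote the tangential directions. Up to permutations, the nonzero derivatives of orders three and four are
$$
u_{111}=C',\qquad u_{1\alpha\beta}=A'\delta_{\alpha\beta},\qquad u_{1111}=C'',\qquad u_{11\alpha\beta}=A''\delta_{\alpha\beta},
$$
$$
u_{\alpha\beta\gamma\iota}=\frac{A'}r\big(\delta_{\alpha\beta}\delta_{\gamma\iota}+\delta_{\alpha\gamma}\delta_{\beta\iota}+\delta_{\alpha\iota}\delta_{\beta\gamma}\big).
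$$
Consequently,
$$
|\nabla^4u|^2=C''^2+6kA''^2+3k(k+2)A'^2/r^2,\qquad u_{ij}u_{ipl}u_{jpl}=CC'^2+k(C+2A)A'^2 .
$$

Define the positive functions
$$
a=mr^2A,\qquad\varepsilon=a\eta=-mr^3A',\qquad b=a/\eta .
$$
They satisfy
$$
\dot a=(1+\theta)a,\qquad\dot\varepsilon=(1+\tau)\varepsilon,\qquad\dot b=(1+2\theta-\tau)b .\tag{4.2}
$$
Write $\langle\phi\rangle=\mathbb E\big[|X_t|^{-8}\phi(|X_t|)\big]$. Since $rA''/A'=\tau-2$, we obtain $m^2J=\langle\varepsilon^2\mathcal F\rangle$, where
$$
\mathcal F=\nu^2+6k(\tau-2)^2+3k(k+2)-12b\eta\big[\theta\tau^2+k(\theta+2)\big]+6b^2(\theta^4+k).\tag{4.3}
$$

*Step 2: Two integrations by parts.* Put $\ell=k-1+r\rho'/\rho=k-1+a-r^2\omega$. Proposition 3.3 gives
$$
\dot\ell-2\ell=-2(k-1)-\varepsilon-r^3\omega'\ge-2(k-1)-\varepsilon .\tag{4.4}
$$
Suppose that $\phi$ is $O(r^8)$ at zero and grows at most polynomially. Integrating $(\rho\,r^{k-7}\phi)'$ gives
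$$
\langle\dot\phi+(\ell-6)\phi\rangle=0 .\tag{4.5}
$$
All the functions to which we apply this satisfy these conditions, because $\omega$ and the derivatives of $u$ are bounded.

Define
$$
Y=2a^3\theta(1-\theta^2)=2\varepsilon^2b\,\theta(1+\theta)\ge0,\qquad V=\dot Y-2(1+\theta)Y .
$$
Apply (4.5) first to $V$ and then to $\ell Y$. With (4.4), this yields
$$
\langle\dot V-6V\rangle=-\langle\ell V\rangle=\big\langle Y(\dot\ell-2\ell+\ell^2-2\eta\ell)\big\rangle\ge-\big\langle Y(\varepsilon+2k-2+\eta^2)\big\rangle .
$$
Therefore
$$
\langle\varepsilon^2\mathcal E\rangle\ge0,\qquad\text{where}\quad\varepsilon^2\mathcal E:=\dot V-6V+(\varepsilon+2k-2+\eta^2)Y .\tag{4.6}
$$

By (3.2) and (4.2), we have $V=\varepsilon^2bg$ with $g=4\theta+4\theta^2-4\theta^3+(6\theta^2-2)\tau$, and
$$
\dot V-6V=\varepsilon^2b\big[(\tau+2\theta-3)g+\dot g\big].
$$
Expanding $\dot g$ by (3.2) and using $\varepsilon=b\eta^2$, we find
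$$
\begin{aligned}
\mathcal E={}&b\big[(6\theta^2-2)\nu-12\theta\eta\tau^2-(2+4\theta-30\theta^2+16\theta^3)\tau-8\theta+4\theta^4\big]\\
&+2b\theta(1+\theta)\big(b\eta^2+\eta^2+2k-2\big).
\end{aligned}\tag{4.7}
$$

*Step 3: A quadratic form.* The terms in $b\tau^2$ cancel in $\mathcal F-\mathcal E$. Expanding (3.3), (4.3) and (4.7) gives the identity
$$
\mathcal F-\mathcal E+8\eta\mathcal N=\big(\nu+(1-3\theta^2)b+4\theta\eta\big)^2+\mathbf y^{\mathsf T}\mathsf M(\theta)\,\mathbf y+(k-1)\mathcal B .\tag{4.8}
$$
Here $\mathbf y=(\tau,b,1)^{\mathsf T}$,
$$
\mathcal B=6(\tau-2)^2+8\eta(\tau-3\theta)+6b^2-8(3-\theta-\theta^2)b+3(k+3),
$$
and $\mathsf M$ is the symmetric matrix with entries
$$
\begin{aligned}
\mathsf M_{11}&=14-16\theta+8\theta^2,&\mathsf M_{12}&=1+2\theta-15\theta^2+8\theta^3,\\
\mathsf M_{22}&=5-2\theta+8\theta^2+2\theta^3-5\theta^4,&\mathsf M_{13}&=-8-8\theta+4\theta^2,\\
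\mathsf M_{33}&=33-24\theta+8\theta^2+32\theta^3-16\theta^4,&\mathsf M_{23}&=-12+5\theta+11\theta^2+13\theta^3-15\theta^4 .
\end{aligned}
$$

By Lemma B.2, $\mathsf M(\theta)\succeq c_0I$ on $[0,1]$ for an absolute constant $c_0>0$, and $\mathcal B\ge0$ when $k\ge2$. When $k=1$, the last term of (4.8) vanishes. Since $\mathcal N\le0$, equations (4.6) and (4.8) give
$$
m^2J=\langle\varepsilon^2\mathcal F\rangle\ge c_0\langle\varepsilon^2b^2\rangle=c_0m^4\,\mathbb EA^4\ge\frac{c_0}n\,m^4\,\mathbb E\operatorname{tr}(\nabla^2u)^4 .\qquad∎
$$

## 5. Gap exclusion

### 5.1. Positive temperature

*Proof of Theorem 1.2.* Let $m$ correspond to $\mu_{\beta,h}$.

*Step 1: The support is an interval.* Suppose that $t_1/L<t_2/L$ are support points with no mass between them. Then $m$ is a positive constant on $(t_1,t_2)$, so $S$ is strictly convex there. By (2.4), $S\le1/L$ at both endpoints, and hence $S<1/L$ inside. This contradicts
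$$
\int_{t_1}^{t_2}S=\Gamma(t_2)-\Gamma(t_1)=(t_2-t_1)/L .
$$
So the support is an interval. Write $t_\pm=Lq_\pm$.

If $h=0$ and $t_->0$, then $S'=D>0$ on $(0,t_-)$. This gives $\Gamma(t_-)<t_-S(t_-)\le t_-/L$, which contradicts (2.4). Thus $q_-=0$ in zero field.

*Step 2: The density.* Suppose that $t_-<t_+$. Then $S=1/L$ on $[t_-,t_+]$. By (2.2) and right continuity,
$$
m=\frac D{2T}\qquad\text{on }[t_-,t_+).\tag{5.1}
$$
The right side is continuous. By (2.3), if $m$ is $C^j$ on this interval, then $D$ and $T$ are $C^{j+1}$. So $m$ is smooth up to both endpoints, as in [AC1]. Differentiating $D=2mT$ gives
$$
2T\,\frac{dm}{dt}=J .\tag{5.2}
$$

For $t>t_0$, equation (5.1) gives $m(t)>0$. So (4.1) makes the density positive, and this includes its one-sided limit at $t_+$.

The remaining case is $t=h=0$. Here $D(0)=0$ by symmetry, so $m(0)=0$ and $J(0)=|\nabla^4u(0,0)|^2$. By Proposition 3.2 and approximation, $K(0,\cdot)$ is nonnegative and nonincreasing. If $\nabla^4u(0,0)=0$, then $K(0,\cdot)\equiv0$, so the radial function $u(0,\cdot)$ is quadratic. This is impossible, and hence $J(0)>0$.

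We have also shown that $c_-=m(t_-)$ is positive exactly when $h>0$.

*Step 3: The upper atom.* On $[t_+,L]$ we have $m=1$ and $u=f+(L-t)/2$. Extending $m$ by one to a later terminal time changes $u$ only by a constant. So Theorem 4.1 shows that $S$ extends to a strictly convex function on $[t_+,\infty)$. This function is positive, and it is integrable because $\Gamma\le1$. Its right derivative $D(t_+)-2T(t_+)$ is therefore negative. By (5.1), $c_+=1-m(t_+-)>0$.

*Step 4: The critical point.* Let $h=0$. If $q_+=0$, then $S(0)=|\nabla^2f(0)|^2=1/n$, and (2.4) gives $\beta\le n$.

If $q_+>0$, then $S(0)=1/L$. Since $\nabla^2u(0,0)$ is a multiple of the identity, $\Delta u(0,0)=\sqrt{n/L}=n/\beta$. Take the trace in (2.1) and use $\Delta f=1-|\nabla f|^2$. This gives
$$
\frac n\beta=1-\Gamma(t_+)+\int_0^{t_+}mS\,dt=\frac1L\int_0^Lm\,dt=1-\int q\,d\mu_{\beta,0}.\tag{5.3}
$$
The right side is less than one, so $\beta>n$. ∎

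### 5.2. Zero temperature

*Proof of Theorem 1.3.* Take $h=0$ and $\beta>n$. Define
$$
\gamma_\beta(s)=\sqrt L\,m(Ls),\qquad u^\beta(s,x)=L^{-1/2}u(Ls,\sqrt L\,x).
$$
Then $u^\beta$ solves the PDE on $[0,1]$ with coefficient $\gamma_\beta$. Its terminal datum differs from $|x|$ by $o(1)(1+|x|)$ as $\beta\to\infty$. By (5.3), $\int_0^1\gamma_\beta=\sqrt n$. From now on, $S,D,T$ refer to $u^\beta$, so that $S=1$ on $[0,q_+]$.

*Step 1: The functions $\gamma_\beta$ form a minimizing family.* Restrict each spin to a cap of radius $1/\beta$ around a ground state, and use the bound on the operator norm of $(g_{ij})$. Uniformly in $N$, this gives
$$
F_N/\beta=N^{-1}\mathbb E\max H_N+O(\beta^{-1}\log\beta).
$$
By the control formula (2.5), the rescaled functional $L^{-1/2}\mathcal P$ equals $\mathcal P_\infty+o(1)$, uniformly on $L^1$-bounded sets of coefficients. Every bounded $\gamma\in\mathcal U$ is an admissible competitor for large $\beta$, and such $\gamma$ are dense in $\mathcal U$. Hence
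$$
\sqrt n\,\lim_NN^{-1}\mathbb E\max H_N=\lim_{\beta\to\infty}\mathcal P_\infty(\gamma_\beta)=\inf_{\mathcal U}\mathcal P_\infty .
$$

*Step 2: A smooth limit.* We have $\gamma_\beta(s)\le\sqrt n/(1-s)$ and $|\nabla u^\beta|\le1$. Differentiate Duhamel's formula and induct on the order. This bounds every spatial derivative of $u^\beta$ of positive order on $[0,s_1]\times\mathbb R^n$, uniformly in $\beta$, for each $s_1<1$.

Hölder's inequality gives $T\ge n^{-1/2}$ on $[0,q_+]$. Since $q_+\to1$, equations (5.1) and (2.3) bound all derivatives of $\gamma_\beta$ on $[0,s_1]$ for large $\beta$. Thus a subsequence converges in $C^\infty_{\rm loc}([0,1))$ to some $\gamma_\star\in\mathcal U$ with $\gamma_\star(0)=0$.

For every $\gamma\in\mathcal U$, the control formula gives
$$
0\le u_\gamma(s_1,x)-|x|-\tfrac12\int_{s_1}^1\gamma\le\sqrt{n(1-s_1)} .
$$
The lower bound uses the constant control $x/|x|$, and the upper bound uses $|v|-\frac12|v|^2\le\frac12$. So $\mathcal P_\infty(\gamma)$ is a continuous function of $\gamma|_{[0,s_1]}$, up to an error of at most $\sqrt{n(1-s_1)}+(1-s_1)\|\gamma\|_1$. It follows that $\mathcal P_\infty(\gamma_\beta)\to\mathcal P_\infty(\gamma_\star)$ along the subsequence. Hence $\gamma_\star$ is a minimizer.

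*Step 3: Strict increase.* By the Cauchy–Schwarz inequality, $\mathbb E\operatorname{tr}(\nabla^2u^\beta)^4\ge T^2$ on $[0,q_+]$. Equations (4.1) and (5.2) are invariant under the rescaling. They give $\gamma_\beta'\ge c\gamma_\beta^2/(2\sqrt n)$, and the same inequality holds for $\gamma_\star$.

Suppose that $\gamma_\star(s)=0$ for some $s\in(0,1)$. Then $D(s)=2\gamma_\beta(s)T(s)\to0$. The drifts are uniformly bounded on $[0,s]$. By Girsanov's theorem, every local limit of $\nabla u^\beta(s,\cdot)$ then has vanishing second derivatives. Such a limit is bounded, and hence constant. This forces $S(s)\to0$, contradicting $S(s)=1$. Therefore $\gamma_\star>0$ and $\gamma_\star'>0$ on $(0,1)$. ∎

## Appendix A. The scalar Parisi formula

Let $R(\sigma,\sigma')=N^{-1}\sum_i\sigma_i\sigma_i'^{\mathsf T}$. The exponent in $F_N$ has covariance $N\xi(R)$, where
$$
\xi(R)=\tfrac{\beta^2}2|R|^2+h^2\operatorname{tr}R .
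$$
A *path* is a left-continuous nondecreasing map from $[0,1]$ to the positive semidefinite matrices. Let $\mathfrak R$ be the Ruelle cascade with uniform overlap. For a path $p$, let $w^p$ be the Gaussian field on $\mathfrak R$ with covariance $p(\alpha\wedge\alpha')$, and set
$$
\psi(p)=\mathbb E\log\iint e^{w^p(\alpha)\cdot\sigma}\,d\lambda\,d\mathfrak R .
$$
Let $\psi_0(p)$ be the same quantity with $-\frac12\sigma\cdot p(1)\sigma$ added to the exponent. Let $\Phi(\xi)$ be the limiting free energy with $-\frac N2\xi(R(\sigma,\sigma))$ added to the exponent. Write $\xi^*$ for the convex conjugate of $\xi$ on $\mathbb R^{n\times n}$.

We use the following result [C1, Theorem 1.1 and the remark after Theorem 1.2]. Let $\xi$ be a differentiable convex covariance function with $\xi(0)=0$ and $\xi(R^{\mathsf T})=\xi(R)$. Assume that $\xi$ and $\nabla\xi$ are nondecreasing on positive semidefinite matrices. Then
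$$
\Phi(\xi)=\min_\pi\Big\{\psi_0(\nabla\xi(\pi))+\tfrac12\int_0^1\xi^*(\nabla\xi(\pi(s)))\,ds\Big\},\tag{A.1}
$$
and the minimum is attained at a path with $\operatorname{tr}\pi(1)\le1$.

We also use Guerra's interpolation [G] between the Hamiltonian and independent copies of $w^p$. For any path $p$ and on any set of configurations, its derivative is
$$
\tfrac12\,\mathbb E\big\langle\xi(R_{11})-p(1)\cdot R_{11}-\xi(R_{12})+p(\alpha^1\wedge\alpha^2)\cdot R_{12}\big\rangle .\tag{A.2}
$$
Here the brackets denote the Gibbs average. Under $\mathbb E\langle\cdot\rangle$, the overlap $\alpha^1\wedge\alpha^2$ is uniform [CM, Proposition 4.8]. The corrections in $\Phi$ and $\psi_0$ cancel the first two terms, so
$$
\Phi(\xi)\le\psi_0(p)+\tfrac12\int_0^1\xi^*(p(s))\,ds\qquad\text{for every path }p.\tag{A.3}
$$

**Lower bound.** We symmetrize by a generic perturbation, in the spirit of [BS, C3]. Let $e$ range over the vectors $e_i$ and $(e_i\pm e_{i'})/\sqrt2$ with $i<i'$. Define
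$$
\xi_y(R)=\xi(R)+\sum_e\sum_{j\ge1}y_{e,j}^2\,(e\cdot Re)^{2j}.
$$
Let $\pi$ minimize (A.1) for $\xi_y$ at the point $y_{e,j}=\delta/j!$, and put $p=\nabla\xi_y(\pi)$.

The function $\Phi(\xi_y)+y_{e,j}^2/2$ is convex in the single variable $y_{e,j}$. With this $p$ held fixed, the right side of (A.3) touches $\Phi(\xi_y)$ from above. That right side is differentiable, because $\xi_y$ is strongly convex. Hence $\Phi(\xi_y)$ is differentiable at this point, with derivative
$$
-y_{e,j}\int_0^1(e\cdot\pi(s)e)^{2j}\,ds .
$$
By invariance under signed permutations, these moments are the same for all $e=e_i$. They are also the same for all $e=(e_i\pm e_{i'})/\sqrt2$. A bounded nonnegative nondecreasing function is determined almost everywhere by its even moments. Thus $\pi$ has equal diagonal entries and zero off-diagonal entries.

Letting $\delta\downarrow0$, we may restrict (A.1) to paths $\pi=q(s)I/n$ with $q\le1$. For such a path, the cascade recursion identifies the functional in (A.1) with $\mathcal P(\mu)-\frac12\xi(I/n)$, where $\mu$ is the law of $q$. Since $\xi(R(\sigma,\sigma))\ge\xi(I/n)$, we conclude that $\liminf F_N\ge\min\mathcal P$.

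**Upper bound.** By Gaussian concentration and a finite covering, it suffices to treat configurations whose self-overlap is within $\delta$ of a fixed matrix $\mathsf Q\succeq0$ of trace one. By rotation invariance, we may take $\mathsf Q$ diagonal with nonincreasing entries. It also suffices to compare with $\mathcal P$ at step functions $m<1$.

For $t\in[t_0,L]$, define
$$
\mathsf p(t)=\big(\nabla\xi(\mathsf Q)-\kappa(t)I\big)_+,\qquad\text{with }\kappa(t)\text{ chosen so that }\operatorname{tr}\mathsf p(t)=n(t+h^2).
$$
Then $\mathsf p(t_0)=0$ and $\mathsf p(L)=\nabla\xi(\mathsf Q)$. The rank $j=j(t)$ of $\mathsf p(t)$ is nondecreasing, and $\partial_t\mathsf p$ is $n/j$ times the projection onto $\mathbb R^j$. Assign to time $t$ the nondecreasing cascade parameter $j(t)m(t)/n$. This defines a path $p$ with $p(1)=\nabla\xi(\mathsf Q)$.

Since $\xi^*(p)=|p-h^2I|^2/(2\beta^2)$, formula (A.2) bounds the restricted free energy by
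$$
\psi(p)-\frac1{2\beta^2}\int_0^Lm(t)\big[n(t+h^2)-j(t)h^2\big]dt+O(\delta^2)\le\psi(p)-\frac1{2L}\int_0^Lt\,m(t)\,dt+O(\delta^2).
$$
Moreover, $\psi(p)=v(t_0,0)$, where $v(L,\cdot)=f$ and $v$ solves, on $\mathbb R^{j(t)}$,
$$
\partial_tv+\frac n{2j}\Delta_{\mathbb R^j}v+\frac m2|\nabla_{\mathbb R^j}v|^2=0 .
$$
For the restriction of $u$ to $\mathbb R^j$, the left side equals $\frac12(\frac nj-1)(C-A)$. This is nonpositive by Proposition 3.2, Lemma 3.1 and approximation. The subspaces shrink in backward time, so comparison on successive intervals gives $v(t_0,0)\le u(t_0,0)$. Hence $\limsup F_N\le\min\mathcal P$. Together with Lemma 2.1, this proves Proposition 1.1. ∎

## Appendix B. Technical lemmas

**Lemma B.1 (Behavior at infinity).** *Let $m$ be a positive step function. For $r\ge1$, and uniformly in $t$, the function $\phi=u-r+\frac k2\log r$ is bounded and satisfies $\partial_r^j\phi=O(r^{-1-j})$ for every $j\ge1$. Consequently,*
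$$
K=2/r+O(r^{-2}),\qquad K'=-2/r^2+O(r^{-3}).
$$

*Proof.* For $f$, the bounds follow from the standard asymptotic expansion of modified Bessel functions. Suppose that they hold for $u$ at the right endpoint of an interval where $m$ is constant. With $u$ taken at that endpoint, put
$$
\Theta(r,z)=u(re_1+z)-r+\tfrac k2\log r .
$$
Then $|\Theta|\le O(1)+|z|$. For $j\ge1$, we also have
$$
|\partial_r^j\Theta|\le O(1)\,(1+|z|)^{j+1}r^{-1-j}.
$$
For $|z|\le r/2$, this follows by expanding $|re_1+z|=r|e_1+z/r|$. For $|z|>r/2$, it follows because the derivatives of $u$ are bounded.

After a backward time $s$, the new function $\phi$ equals $m^{-1}\log\mathbb Ee^{m\Theta(r,W_s)}$. Its $j$th derivative is a sum of joint cumulants of the variables $\partial_r^i\Theta$ under the tilted Gaussian law, with total order $j$. That law has uniformly bounded moments, so each term is $O(r^{-1-j})$. Induction over the steps proves the first claim.

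It follows that $rC=\frac k{2r}+O(r^{-2})$ and $C'+kA'=-kr^{-2}+O(r^{-3})$, and both expansions may be differentiated. This gives the estimates for $K$. ∎

**Lemma B.2 (Positivity).** *The matrix $\mathsf M(\theta)$ is uniformly positive definite on $[0,1]$. If $k\ge2$, then $\mathcal B>0$ for all $\theta\in[0,1]$ and all real $\tau,b$.*

*Proof.* Recall that $\eta=1-\theta$. The first two leading principal minors are $\mathsf M_{11}=6+8\eta^2$ and
$$
\mathsf M_{11}\mathsf M_{22}-\mathsf M_{12}^2=69\eta^6+302\theta\eta^5+685\theta^2\eta^4+1028\theta^3\eta^3+664\theta^4\eta^2+224\theta^5\eta+32\theta^6 .
$$
Both are positive on $[0,1]$. The determinant is $\sum_ic_i\theta^i=\sum_id_i\theta^i\eta^{10-i}$, with the following coefficients.

| $i$ | 0 | 1 | 2 | 3 | 4 | 5 | 6 | 7 | 8 | 9 | 10 |
|---|---|---|---|---|---|---|---|---|---|---|---|
| $c_i$ | 133 | −1384 | 7180 | −8164 | −15425 | 39704 | −23962 | −6100 | 11170 | −2944 | −136 |
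| $d_i$ | 133 | −54 | 709 | 15412 | 40141 | 36922 | 13589 | 2636 | 520 | 384 | 72 |

Only $d_1$ is negative, and $133\eta^2-54\theta\eta+709\theta^2>0$. So $\det\mathsf M>0$ on $[0,1]$. Sylvester's criterion and compactness give the first claim.

For $k\ge2$, minimizing $\mathcal B$ over $\tau$ and $b$ gives
$$
3\mathcal B\ge13-56\theta+104\theta^2-16\theta^3-8\theta^4\ge13-56\theta+80\theta^2>0 .\qquad∎
$$
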